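\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ad}{ad}

\title{HT-GS: A Hierarchical Tucker--Galerkin Sweep and an Area Law for
Gapped Hamiltonians on Trees and Graphs of Bounded Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

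\begin{document}
\maketitle

\begin{abstract}
We study ground states of gapped quantum spin systems whose interaction graph
has bounded degree and is a tree or, more generally, has bounded treewidth.
Polynomial time algorithms were known for chains and for trees of subquadratic
volume growth. For unique ground states we prove an area law and give a
deterministic polynomial time algorithm without any growth condition.

We build on the Hierarchical Tucker--Adaptive Wavelet Galerkin Method of Ali
and Urban \cite{AU}. It selects product trial spaces from low dimensional
contractions, and it controls ranks through polynomials in a separably
preconditioned operator.

We first show that, on every graph of bounded degree, the ground energy is
attained up to a prescribed error by a tensor whose rank across a given cut is
bounded in terms of the number of cut edges. This needs no spectral gap. The
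proof places the factors of the preconditioned operator in a nuclear
$C^*$-algebra. With a gap, we deduce algebraic decay of the singular values and
the area law. We then construct the algorithm and prove convergence and
complexity estimates. All exponents are explicit. The prefactors come from a
compactness argument and are not.
\end{abstract}

\noindent\textbf{Key words.} High Dimensional, Hierarchical Tucker, Tree Tensor
Networks, Area Law, Ground States, Galerkin Methods

\smallskip
\noindent\textbf{AMS subject classifications.} 65F15, 15A69, 81P40, 46L06

\section{Introduction}

The state of $d$ interacting quantum spins is a tensor of order $d$. Finding the
state of lowest energy is therefore an eigenvalue problem of exponential size.
Low rank tensor methods often solve it well in practice, but the class of
systems for which they provably do so is small.

We consider the problem $Hu=\lambda_1u$ for $H=\sum_eh_e$, where $e$ runs over
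the edges of a graph of bounded degree and $h_e$ is a bounded interaction
between the two endpoints. We assume that the lowest eigenvalue $\lambda_1$ is
simple and is separated from the rest of the spectrum by a fixed gap. Nothing is
assumed about subsystems. There are two questions: whether $u$ has good low rank
approximations, and whether they can be found efficiently. To our knowledge,
both have remained open even for the complete binary tree.

\subsubsection*{Area Laws}
An \emph{area law} bounds the entanglement entropy of a set of sites by a
multiple of the number of edges leaving the set. Hastings \cite{Has} proved it
for chains, and Arad, Kitaev, Landau and Vazirani \cite{AKLV} improved the bound
with Chebyshev filters. Abrahamsen \cite{Abr} treated trees of discrete fractal
dimension $\beta<2$, in which balls of radius $n$ have $O(n^\beta)$ vertices. A
recent preprint \cite{OA1} proves the area law on induced subgraphs of the square
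lattice, and its companion \cite{OA2} proves the existence of polynomial size
tensor network approximations on square grids. All these graphs have at most
quadratic growth, whereas a binary tree grows exponentially.

A small cut and a gap are not sufficient by themselves. Aharonov et al.\
\cite{AHL} constructed gapped systems with unbounded entropy across a single
edge. In their examples the total interaction strength at a site grows with the
system. General positive results therefore carry an extra hypothesis, such as a
good low rank starting vector \cite{KU} or a gapped path to a decoupled system
\cite{Kim}.

\subsubsection*{Ground State Algorithms}
The standard heuristic for chains is White's density matrix renormalization
group \cite{Whi}. Polynomial time algorithms for gapped chains are due to Landau,
Vazirani and Vidick \cite{LVV}, Huang \cite{Hua}, and Arad, Landau, Vazirani and
Vidick \cite{ALVV}. The last of these was extended in \cite{Abr} to trees with
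$\beta<2$. For classical spins, by comparison, dynamic programming works on every
graph of bounded treewidth, whatever its growth.

\subsubsection*{Hierarchical Tucker--Galerkin Sweep (HT-GS)}
We show that no growth condition is needed in the quantum case either. For fixed
local dimension, degree and gap, we obtain the following.
\begin{itemize}
\item On \emph{every} graph, the entropy across a cut is bounded by a function
of the number of cut edges (Theorem~\ref{thm:decay}). Thus the phenomenon of
\cite{AHL} cannot occur at bounded degree and interaction strength.
\item On trees and on graphs of bounded treewidth, the area law holds for every
set of sites (Corollary~\ref{cor:area}).
\item On the same graphs, a tensor in the Hierarchical Tucker (HT) format
\cite{HK} with energy error $\varepsilon$ can be computed deterministically with
a number of operations polynomial in $d$ and $1/\varepsilon$
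(Theorem~\ref{thm:main}).
\end{itemize}

Our method adapts the central idea of Ali and Urban \cite{AU}, who solve
elliptic equations by a sequence of Galerkin problems on product spaces. They
choose the factors of these spaces by thresholding low dimensional
\emph{contractions}. Their ranks stay under control because the inner iterates
are polynomials in an operator with a \emph{separable preconditioner}. Both tools
go back to Bachmayr and Dahmen \cite{BD1,BD2}. Here the preconditioner is the
Hamiltonian with the cut edges removed, and the contractions are matrices. We
majorize the contractions of all iterates using data from one side of the cut
only. The iteration itself, which lives in a space of exponential dimension, is
never carried out.

The main difficulty is the existence of a starting vector of bounded rank. Our
new observation is that bounded degree forces the factors of the preconditioned
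operator, in the limit of large systems, into a nuclear $C^*$-algebra. The
relevance of nuclearity to finite dimensional approximation of bipartite
correlations is known from Tsirelson's problem \cite{SW}. We are not aware of an
earlier use of it to prove an area law.

\subsubsection*{Organization of the Paper}
Section~\ref{sec:prelim} fixes the setting and states the results we quote.
Section~\ref{sec:approx} proves the rank bounds and the area law.
Section~\ref{sec:gs} describes HT-GS, proves convergence and complexity
estimates, and discusses the hypotheses.

\section{Preliminaries}\label{sec:prelim}

We introduce the model, the tensor notation and the preconditioner, and we
recall what is needed about nuclear algebras.

\subsection{Gapped Hamiltonians}
Let $d,q\ge2$, $V_j:=\C^q$ and $V_\alpha:=\bigotimes_{j\in\alpha}V_j$ for
$\alpha\subset\{1,\dots,d\}$. We write $\bar\alpha$ for the complement of
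$\alpha$. Given a graph on $\{1,\dots,d\}$, a \emph{Hamiltonian} is an operator
\[
  H=\sum_eh_e\quad\text{on }V_1\otimes\dots\otimes V_d,\qquad 0\le h_e\le I,
\]
where $h_e$ acts on the two endpoints of the edge $e$. Its \emph{degree} is the
maximal degree of the graph. Let $\lambda_1\le\lambda_2\le\dots$ be its
eigenvalues, counted with multiplicity. We say that $H$ has \emph{gap}
$\gamma\in(0,1]$ if $\lambda_2-\lambda_1\ge\gamma$. A unit eigenvector $u$ for
$\lambda_1$ is a \emph{ground state}. We use the last two terms for other
Hermitian matrices as well.

The set of edges between $\alpha$ and $\bar\alpha$ is $\partial\alpha$, and
$H_\alpha$ is the sum of the $h_e$ with both endpoints in $\alpha$. The
\emph{compression} of an operator to a subspace is its Galerkin matrix in an
orthonormal basis of that subspace.

\subsection{Tensor Formats}
Let $W,W'$ be finite dimensional Hilbert spaces. A tensor $v\in W\otimes W'$ has
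a matricization $\mc M(v)$ with singular values
$\sigma_1\ge\sigma_2\ge\dots$. We set
\[
  \rank v:=\rank\mc M(v),\qquad \|v\|_*:=\sum_i\sigma_i,\qquad
  e(v,r):=\Big(\sum_{i>r}\sigma_i^2\Big)^{1/2}\quad(r>0).
\]
Thus $e(v,r)$ is the distance from $v$ to the tensors of rank at most $r$, and it
is attained by the truncated singular value decomposition (SVD). The
\emph{contraction} of $v$ is the positive semidefinite matrix
\[
  \pi(v):=\mc M(v)\mc M(v)^*\quad\text{on }W .
\]
The contractions of \cite{BD1,AU} are the square roots of its diagonal entries.
We have $\mc M((X\otimes Y)v)=X\mc M(v)Y^T$ and
$\ip{x}{\pi(v)x}=\|\mc M(v)^*x\|^2$. Together with the Cauchy--Schwarz
inequality, this gives
\begin{equation}\label{eq:contr}
  \pi((X\otimes Y)v)\le X\pi(v)X^*\ \text{ if }\|Y\|\le1,\qquad
  \pi\Big(\sum_jc_jv_j\Big)\le\Big(\sum_j|c_j|\Big)\sum_j|c_j|\,\pi(v_j).
\end{equation}
The second inequality also holds for integrals.

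For $W=V_\alpha$ and $W'=V_{\bar\alpha}$ we write $\rank_\alpha$ and $e_\alpha$.
The \emph{entanglement entropy} is
$\Ent(\alpha):=-\sum_i\sigma_i^2\ln\sigma_i^2$, formed with the singular values
of the ground state. It is the von Neumann entropy of $\pi(u)$, and hence it is
subadditive over disjoint sets.

A \emph{dimension tree} is a rooted binary tree of sets. Its root is
$\{1,\dots,d\}$, its leaves are the singletons, and each interior node $\alpha$
is the disjoint union of its children $\alpha_1,\alpha_2$. An HT tensor is given
by subspaces $U_{\{j\}}\subset V_j$ and
$U_\alpha\subset U_{\alpha_1}\otimes U_{\alpha_2}$, together with a vector in the
product of the two spaces below the root. Its ranks are the numbers
$\dim U_\alpha$.

The \emph{width} of a dimension tree is the maximum of $|\partial\alpha|$ over
its nodes. It is at least the degree of the graph. If the graph is a tree of
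degree $b$, there is a dimension tree of width $b$: root the graph, and join each
vertex to the subtrees of its children one at a time. If the graph has degree $b$
and treewidth $t$, there is one of width at most $b(t+1)$. To see this, attach
each vertex as a leaf to a copy of a bag containing it in a binary tree
decomposition. For each resulting cut, one bag meets all the cut edges. For fixed
$t$, a tree decomposition can be found in linear time \cite{Bod}. We therefore
regard the dimension tree as part of the input.

\subsection{Separable Preconditioning}\label{sec:prec}
All our estimates concern one cut at a time, in the following normal form.

\begin{definition}
A \emph{split operator} with $p$ terms on $W\otimes W'$ is an operator
\[
  L=A\otimes I+I\otimes B+K,\qquad K=\frac1p\sum_{i=1}^pX_i\otimes Y_i,
\]
where $A,B$ are Hermitian with smallest eigenvalue $0$, the $X_i,Y_i$ are
Hermitian of norm at most $1$, and $0\le K\le I$. We write $\mu$ for the smallest
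eigenvalue of $L$ and $J(v):=\ip{v}{(L-\mu)v}$ for the excess energy.
\end{definition}

Testing with a product of null vectors of $A$ and $B$ shows that $0\le\mu\le1$.

Let $|\partial\alpha|\le k$ and $p:=kq^2$. We expand each $h_e$,
$e\in\partial\alpha$, at its endpoint in $\alpha$ in the basis
\begin{equation}\label{eq:basis}
  E_{jj},\qquad E_{jl}+E_{lj},\qquad \mathrm i(E_{jl}-E_{lj})\qquad(j<l),
\end{equation}
where the $E_{jl}$ are the $q\times q$ matrix units. The coefficients are the
operator real and imaginary parts of blocks of $h_e$, so they are Hermitian of
norm at most $1$. It follows that, for any subspaces $W\subset V_\alpha$ and
$W'\subset V_{\bar\alpha}$, \emph{the compression of $H/p$ to $W\otimes W'$ is a
split operator plus a constant}. Here $A$ is the compression of $H_\alpha/p$
minus its smallest eigenvalue. The $X_i$ are the compressions of the matrices
\eqref{eq:basis} at the endpoints of the cut edges, padded with zeros if
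necessary.

The norms of $A$ and $B$ may grow with $d$. Nevertheless, truncation has little
effect on the energy. A similar observation is used in \cite{Hua}.

\begin{lemma}\label{lem:trunc}
Let $L$ be a split operator and $\|z\|\le1$. Let $z'$ be a truncated SVD of $z$,
or let $z'=(I\otimes Q)z$ with a spectral projection $Q$ of $B$. Then
$J(z')\le J(z)+2\|z-z'\|$.
\end{lemma}
\begin{proof}
Put $L_0:=A\otimes I+I\otimes B\ge0$. We have $\ip{z'}{L_0(z-z')}=0$. In the
first case this holds because $z'$ and $z-z'$ have orthogonal left factors and
orthogonal right factors. In the second case $I\otimes Q$ commutes with $L_0$.
Hence $\ip{z'}{L_0z'}\le\ip{z}{L_0z}$. The remaining part $K-\mu$ of $L-\mu$ has
norm at most $1$, and $\|z'\|\le1$.
\end{proof}

We precondition with the decoupled operator. Set
\[
  D:=I+A\otimes I+I\otimes B,\qquad \|v\|_D^2:=\ip{v}{Dv},\qquad S:=D^{-1/2},
\]
and
\begin{equation}\label{eq:M}
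  M:=I-S(L-\mu)S=S(1+\mu-K)S .
\end{equation}
As in \cite{BD2,AU}, we approximate $S$ by exponential sums. For
$0<\delta\le\frac12$ there are $m\in\N$, $a_j\in\R$ and $t_j>0$, depending only
on $\delta$, with
\[
  \sup_{x\ge0}\Big|(1+x)^{-1/2}-\sum_{j=1}^ma_je^{-t_jx}\Big|\le\delta .
\]
We need no rate, so the Stone--Weierstrass theorem suffices. Define
\begin{equation}\label{eq:Sd}
  S_\delta:=\sum_{j=1}^ma_j\,e^{-t_jA}\otimes e^{-t_jB},\qquad
  M_\delta:=S_\delta(1+\mu-K)S_\delta .
\end{equation}

\begin{lemma}\label{lem:prec}
Let $L$ be a split operator.
\begin{enumerate}
\item[(i)] We have $0\le M\le I$, $\|M\|=1$, $M_\delta\ge0$,
$\|S-S_\delta\|\le\delta$ and $\|M-M_\delta\|\le5\delta$.
\item[(ii)] Let $L$ have gap $g\in(0,1]$ and ground state $u$. Then
$\|z\|_D^2\le3J(z)/g$ for $z\perp u$. The eigenvalue $1$ of $M$ is simple, and
all other eigenvalues lie in $[0,1-g/3]$.
\end{enumerate}
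\end{lemma}
\begin{proof}
The operator $L-\mu$ is positive semidefinite and singular, and
$0\le1+\mu-K\le2$. This gives the first three claims in (i). The fourth follows
from the spectral theorem. Since $\|S\|\le1$, we get
$\|M-M_\delta\|\le2(2\delta+\delta^2)\le5\delta$.

For $z\perp u$ we have $g\|z\|^2\le J(z)$, and so
$\|z\|_D^2\le J(z)+2\|z\|^2\le3J(z)/g$. With $x=S^{-1}z$, this says that
$\ip{x}{(I-M)x}\ge\frac g3\|x\|^2$ on a subspace of codimension one. The min-max
principle gives (ii).
\end{proof}

\subsection{Nuclear Algebras}\label{sec:nuc}
A $C^*$-algebra $\mc I$ is \emph{nuclear} if, for every $C^*$-algebra $\mc B$,
the algebraic tensor product $\mc I\odot\mc B$ has only one $C^*$-norm. We use
this as follows, see \cite[Chapter 3]{BO}. Let $\mc I$ and $\mc B$ be
$C^*$-algebras of operators on Hilbert spaces $\mc X$ and $\mc Y$, with $\mc I$
nuclear. Then every $*$-homomorphism $\phi$ from $\mc I\odot\mc B$ into a
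$C^*$-algebra satisfies
\begin{equation}\label{eq:nuc}
  \|\phi(Z)\|\le\|Z\|_{\mc X\otimes\mc Y\to\mc X\otimes\mc Y},
  \qquad Z\in\mc I\odot\mc B .
\end{equation}
We quote three classical results.
\begin{enumerate}
\item[(N1)] The closure of an increasing union of finite dimensional
$C^*$-algebras is nuclear \cite{BO}.
\item[(N2)] Let $(\tau_s)_{s\in\R}$ be a group of automorphisms of a nuclear
$C^*$-algebra $\mc F$ such that $s\mapsto\tau_s(x)$ is norm continuous for every
$x\in\mc F$. Then the crossed product $\mc F\rtimes_\tau\R$ is nuclear
\cite[Chapter 7]{Wil}.
\item[(N3)] The image of a nuclear $C^*$-algebra under a $*$-homomorphism is
nuclear. This theorem of Choi and Effros \cite{CE} rests on the work of Connes
\cite{Con}; see also \cite[Chapters 9 and 10]{BO}.
\end{enumerate}

\begin{corollary}\label{cor:cross}
Let $\mc F$ be unital and let $\mc F,\tau$ be as in (N2). Let $\rho$ be a unital
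representation of $\mc F$ on a Hilbert space, and let $\bar A$ be a self-adjoint
operator on that space with
$e^{\mathrm is\bar A}\rho(x)e^{-\mathrm is\bar A}=\rho(\tau_s(x))$ for all $s$
and $x$. Then the closed span of
$\{\rho(x)f(\bar A):x\in\mc F,\ f\in C_0(\R)\}$ is a nuclear $C^*$-algebra.
\end{corollary}
\begin{proof}
By the definition of the crossed product, the map
$F\mapsto\int\rho(F(s))e^{\mathrm is\bar A}\,ds$ extends from $C_c(\R,\mc F)$ to
a $*$-homomorphism on $\mc F\rtimes_\tau\R$. The functions
$F(s)=\varphi(s)x$, $\varphi\in C_c(\R)$, span a dense subspace of the crossed
product, and the Fourier transforms of such $\varphi$ are dense in $C_0(\R)$.
The image is therefore the stated closed span. Now apply (N2) and (N3).
\end{proof}

\section{Low rank approximability of ground states}\label{sec:approx}

We first find a starting vector whose rank does not depend on $d$. We then
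improve it by a preconditioned iteration and deduce the area law.

\subsection{A starting vector of bounded rank}
We argue by compactness. Fix $q,b,k$. Consider a sequence of Hamiltonians
$H^\nu$, $\nu\in\N$, of degree at most $b$ and on any numbers of sites, and sets
$\alpha^\nu$ with $|\partial\alpha^\nu|\le k$. Let $L^\nu$ be the associated
split operators on $V_{\alpha^\nu}\otimes V_{\bar\alpha^\nu}$ with $p=kq^2$
terms. All objects belonging to $L^\nu$ carry the superscript $\nu$.

Limits in $\nu$ are taken along a fixed free ultrafilter. Let $\mc X$ be the
ultraproduct of the spaces $V_{\alpha^\nu}$. This is the Hilbert space of
bounded sequences $(\xi^\nu)$ with inner product
$\lim\ip{\xi^\nu}{\zeta^\nu}$, modulo sequences of norm zero. A bounded sequence
of operators $x^\nu$ on $V_{\alpha^\nu}$ defines an operator $[x^\nu]$ on $\mc X$
of norm $\lim\|x^\nu\|$. These operators form a $C^*$-algebra $\mc Q$. In the
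same way, the spaces $V_{\bar\alpha^\nu}$ give a Hilbert space $\mc Y$ and a
$C^*$-algebra $\mc B$ of operators on $\mc Y$.

\begin{lemma}\label{lem:nuclear}
There is a nuclear $C^*$-algebra $\mc I\subset\mc Q$ that contains
$[e^{-tA^\nu}]$ and $[X_i^\nu e^{-tA^\nu}]$ for all $t>0$ and $1\le i\le p$.
\end{lemma}
\begin{proof}
1. For $n\ge0$, consider the sites of $\alpha^\nu$ that can be reached from an
endpoint of a cut edge by a path of length at most $n$ inside $\alpha^\nu$. There
are at most $\ell_n:=k(b+1)^n$ of them. Let $\mc F_n$ consist of all
$[x^\nu]\in\mc Q$ with $x^\nu$ acting on these sites only. It is an ultraproduct
of algebras of dimension at most $q^{2\ell_n}$, so it is finite dimensional. By
(N1), the unital algebra $\mc F:=\overline{\bigcup_n\mc F_n}$ is nuclear. It
contains every $[X_i^\nu]$.

2. Let $U_s:=[e^{\mathrm isA^\nu}]$ and $\tau_s(x):=U_sxU_s^*$. We show that
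$\tau$ restricts to a group on $\mc F$ as in (N2), by the usual commutator
expansion \cite[Section 6.2]{BR}. Let $x=[x^\nu]\in\mc F_n$, put $\ell:=\ell_n$,
and write $\ad y:=A^\nu y-yA^\nu$.

Up to a constant, $A^\nu$ is a sum of edge terms of norm at most $1$. An operator
supported on $j$ sites commutes with all but at most $bj$ of them, and each
nonzero commutator is supported on at most $j+1$ sites. Hence
$[\ad^jx^\nu]\in\mc F_{n+j}$ and
\[
  \|\ad^jx^\nu\|\le(2b)^j\,\ell(\ell+1)\cdots(\ell+j-1)\,\|x^\nu\|
  \le2^\ell(4b)^j\,j!\,\|x^\nu\| .
\]
The series $\sum_j(\mathrm is)^j\ad^jx^\nu/j!$ therefore converges uniformly in
$\nu$ and in $|s|\le1/(8b)$. For these $s$, the element $\tau_s(x)$ lies in
$\mc F$ and depends continuously on $s$. The interval does not depend on $n$, and
each $\tau_s$ is isometric. So both statements extend to all $x\in\mc F$ by
density, and then to all $s\in\R$ by the group law.

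3. The group $U_s$ need not be strongly continuous on $\mc X$, so we pass to a
subspace. Let
\[
  R^\nu:=(I+A^\nu)^{-1},\qquad R:=[R^\nu],\qquad
  \mc X_0:=\overline{\ran R}=(\ker R)^\perp .
\]
On $\mc X_0$ the operator $R$ is positive and injective, so $\bar A:=R^{-1}-I$ is
self-adjoint there. Let $f\in C_0(\R)$. Then $f(A^\nu)=\tilde f(R^\nu)$, where
$\tilde f(y):=f(1/y-1)$ extends continuously to $[0,1]$ with $\tilde f(0)=0$.
Polynomial approximation gives $[f(A^\nu)]=\tilde f(R)$. Thus
\begin{equation}\label{eq:fA}
  [f(A^\nu)]=f(\bar A)\oplus0\quad\text{on }\mc X=\mc X_0\oplus\ker R .
\end{equation}
The choice $f(y)=e^{\mathrm isy}/(1+|y|)$ yields $U_sR=e^{\mathrm is\bar A}R$.
Hence $U_s$ restricts to $e^{\mathrm is\bar A}$ on $\mc X_0$.

4. For $x=[x^\nu]\in\mc F_n$, the sequence $\ad x^\nu$ is bounded and
\[
  x^\nu R^\nu=R^\nu\big(x^\nu+(\ad x^\nu)R^\nu\big).
\]
So $x$ maps $\ran R$ into itself, and $\mc F$ leaves $\mc X_0$ invariant. Let
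$\rho$ be the restriction of $\mc F$ to $\mc X_0$. By steps 2 and 3,
Corollary~\ref{cor:cross} applies to $\rho$ and $\bar A$.

Let $\mc I\subset\mc Q$ be the closed span of the operators $x[f(A^\nu)]$ with
$x\in\mc F$ and $f\in C_0(\R)$. By \eqref{eq:fA} they equal
$\rho(x)f(\bar A)\oplus0$, so $\mc I$ is a nuclear $C^*$-algebra. Taking
$f(y)=e^{-t|y|}$ and $x=I$ or $x=[X_i^\nu]$ shows that it contains the required
elements.
\end{proof}

\begin{theorem}\label{thm:start}
For all $q,b,k\in\N$ and $\eta>0$ there is an integer $r_0=r_0(q,b,k,\eta)$ with
the following property. For every Hamiltonian $H$ of degree at most $b$, gapped
or not, and every set $\alpha$ with $|\partial\alpha|\le k$, there is a unit
vector $v$ with
\[
  \rank_\alpha v\le r_0,\qquad \ip{v}{Hv}\le\lambda_1+\eta .
\]
\end{theorem}
\begin{proof}
Suppose not. Then there is a sequence as above with
\begin{equation}\label{eq:contra}
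  J^\nu(z)>\frac\eta p\|z\|^2\qquad
  \text{for all }z\ne0\text{ with }\rank z\le\nu .
\end{equation}
Put $\delta:=\min\{1,\eta/p\}/40$, and fix $m,a_j,t_j$ as in \eqref{eq:Sd}.

1. Multiplying out \eqref{eq:Sd} gives
$M_\delta^\nu=\sum_lx_l^\nu\otimes y_l^\nu$, with a finite index set that does
not depend on $\nu$. Each $x_l^\nu$ has the form
$e^{-t_jA^\nu}e^{-t_{j'}A^\nu}$ or $e^{-t_jA^\nu}X_i^\nu e^{-t_{j'}A^\nu}$. The
scalar factors are absorbed into the bounded sequences $y_l^\nu$. By
Lemma~\ref{lem:nuclear},
\[
  Z:=\sum_l[x_l^\nu]\otimes[y_l^\nu]\in\mc I\odot\mc B .
\]
The rule $[x^\nu]\otimes[y^\nu]\mapsto[x^\nu\otimes y^\nu]$ defines a
$*$-homomorphism from $\mc I\odot\mc B$ to the bounded operators on the
ultraproduct of the spaces $V_{\alpha^\nu}\otimes V_{\bar\alpha^\nu}$. By
\eqref{eq:nuc} and Lemma~\ref{lem:prec}(i),
\begin{equation}\label{eq:key}
  \|Z\|_{\mc X\otimes\mc Y\to\mc X\otimes\mc Y}
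  \ge\lim\|M_\delta^\nu\|\ge1-5\delta .
\end{equation}

2. Finite sums $\xi=\sum_{l=1}^r\xi_l\otimes\zeta_l$ are dense in
$\mc X\otimes\mc Y$. Choosing representatives of $\xi_l$ and $\zeta_l$ gives
tensors $\xi^\nu$ of rank at most $r$ with
\[
  \|\xi\|=\lim\|\xi^\nu\|,\qquad
  \ip{\xi}{Z\xi}=\lim\ip{\xi^\nu}{M_\delta^\nu\xi^\nu}\ge0 .
\]
In particular $Z$ is positive. By \eqref{eq:key}, some finite sum $\xi$ of norm
$1$ satisfies $\ip{\xi}{Z\xi}>1-6\delta$. Let $r$ be its number of terms. Since
the ultrafilter is free, there is an index $\nu\ge mr$ for which
$v:=\xi^\nu/\|\xi^\nu\|$ satisfies $\ip{v}{M_\delta^\nu v}>1-6\delta$. We fix
this $\nu$ and drop the superscript. Then $\rank v\le r$ and
$\ip{v}{Mv}>1-11\delta$.

3. Let $z:=Sv$, so that $\|z\|\le1$. The two expressions in \eqref{eq:M} give
\[
  J(z)<11\delta,\qquad 2\|z\|^2>1-11\delta .
\]
The tensor $S_\delta v$ has rank at most $mr$ and lies within $\delta$ of $z$.
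The SVD truncation $z'$ of $z$ to rank $mr$ therefore satisfies
$\|z-z'\|\le\delta$. Lemma~\ref{lem:trunc} gives $J(z')\le13\delta$, and
\[
  \|z'\|^2=\|z\|^2-\|z-z'\|^2\ge\tfrac12(1-11\delta)-\delta^2\ge\tfrac13 .
\]
Thus $J(z')\le39\delta\|z'\|^2<\frac\eta p\|z'\|^2$ and $\rank z'\le\nu$, which
contradicts \eqref{eq:contra}.
\end{proof}

\begin{remark}
The graph enters only through steps 1 and 2 of Lemma~\ref{lem:nuclear}, and only
on the side $\alpha$. The theorem remains true if $H_{\bar\alpha}$ is replaced by
an arbitrary Hermitian operator on $V_{\bar\alpha}$.
\end{remark}

\subsection{Preconditioned polynomial iteration}
Let $L$ be a split operator on $W\otimes W'$. Its preconditioned Richardson map
is
\[
  T:=I-D^{-1}(L-\mu)=D^{-1}(1+\mu-K)=SMS^{-1}.
\]
For a matrix $G$ on $W$ we define
\begin{equation}\label{eq:Phi}
  \Phi(G):=\int_0^\infty e^{-t}e^{-tA}
  \Big(\frac23G+\frac1{3p}\sum_{i=1}^pX_iGX_i\Big)e^{-tA}\,dt .
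\end{equation}
This linear map preserves the order of Hermitian matrices, and
$\tr\Phi(G)\le\tr G$ for $G\ge0$. It involves neither $B$, nor the $Y_i$, nor
$\mu$. Even so, it controls the action of $T$ on contractions.

\begin{lemma}\label{lem:major}
For all $v\in W\otimes W'$ we have $\|Tv\|_*\le3\|v\|_*$ and
$\pi(Tv)\le9\,\Phi(\pi(v))$.
\end{lemma}
\begin{proof}
We write
\[
  T=\int_0^\infty e^{-t}\Big((1+\mu)\,e^{-tA}\otimes e^{-tB}
  +\frac1p\sum_{i=1}^pe^{-tA}X_i\otimes e^{-tB}Y_i\Big)\,dt .
\]
This is a superposition of products $X\otimes Y$ with $\|X\|,\|Y\|\le1$, and its
total weight is $2+\mu\le3$. Such products do not increase $\|\cdot\|_*$, which
proves the first claim. The second follows from \eqref{eq:contr} and
$1+\mu\le2$.
\end{proof}

Singular value decay has been derived from convergent iterations in
\cite{AKLV,KU}, and from bounds on sums of singular values in \cite{Kim}. The
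next result also identifies the approximating subspace from data on $W$ alone.

\begin{proposition}\label{prop:mark}
Let $L$ have gap $g\in(0,1]$ and ground state $u$. Let $G_0\ge0$ be a matrix on
$W$, and suppose that there is a unit vector $v$ with
\begin{equation}\label{eq:seed}
  \rank v\le r,\qquad J(v)\le g/16,\qquad \pi(v)\le G_0 .
\end{equation}
For $0<\delta\le\frac12$ set
\begin{equation}\label{eq:Ntheta}
  N:=\Big\lceil\frac2{\sqrt g}\ln\frac2\delta\Big\rceil,\qquad
  \theta:=\frac{\delta^4}{16\,r\,14^{4N}},\qquad
  G:=\sum_{j=0}^N\Phi^j(G_0).
\end{equation}
Then the spectral projection $P$ of $G$ for the eigenvalues above $\theta$
satisfies
\[
  \|u-(P\otimes I)u\|\le2\delta,\qquad
  \rank P\le r\,(\tr G_0)\,(2/\delta)^{40/\sqrt g}.
\]
\end{proposition}
\begin{proof}
1. Write $v=au+z$ with $z\perp u$. Then $J(z)=J(v)\le g/16$. Hence
$\|z\|^2\le1/16$ and $|a|^2\ge15/16$, and Lemma~\ref{lem:prec}(ii) gives
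$\|z\|_D^2\le3/16$. Let $cu$ be the $D$-orthogonal projection of $v$ onto the
span of $u$. Since $\|u\|_D\ge1$,
\[
  |c|\ge|a|-\|z\|_D\ge\tfrac12,\qquad \|v-cu\|_D\le\|z\|_D\le\tfrac12 .
\]

2. Let $\varrho:=1-g/3\ge2/3$, let $C_N$ be the Chebyshev polynomial of degree
$N$, and put $Q_N(x):=C_N(x/\varrho)/C_N(1/\varrho)$. Then $Q_N(1)=1$, and on
$[0,\varrho]$ we have
\[
  |Q_N|\le\frac1{C_N(1/\varrho)}\le2\big(1+\sqrt{2g/3}\big)^{-N}
  \le2e^{-N\sqrt g/2}\le\delta .
\]
The map $T$ is self-adjoint in the $D$-inner product and fixes $u$. By
Lemma~\ref{lem:prec}(ii), its other eigenvalues lie in $[0,\varrho]$. So
$y:=c^{-1}Q_N(T)v$ satisfies
\[
  \|y-u\|\le\|y-u\|_D=|c|^{-1}\|Q_N(T)(v-cu)\|_D\le\delta .
\]

3. By the three-term recurrence, the absolute values of the coefficients of
$C_N$ sum to at most $3^N$. Thus $y=\sum_{j=0}^Nc_jT^jv$ with
$\sum_j|c_j|\le2(9/2)^N$. Lemma~\ref{lem:major}, \eqref{eq:contr} and
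$\|v\|_*\le\sqrt r$ give
\[
  \|y\|_*\le2\cdot14^N\sqrt r,\qquad \pi(y)\le4\cdot14^{2N}G .
\]
The matrix $(I-P)\mc M(y)$ therefore has spectral norm at most
$2\cdot14^N\sqrt\theta$, and the sum of its singular values is at most
$\|y\|_*$. Its squared Frobenius norm is at most the product of the two, so
\[
  \|y-(P\otimes I)y\|^2\le4\cdot14^{2N}\sqrt{r\theta}=\delta^2 .
\]
With step 2, this proves the error bound.

4. We have $\rank P\le\tr G/\theta\le(N+1)\tr G_0/\theta$. The rank bound follows
from $(N+1)14^{4N}\le e^{12N}$ and $N\le3g^{-1/2}\ln(2/\delta)$.
\end{proof}

\subsection{The area law}
We now apply the iteration to the starting vector of Theorem~\ref{thm:start}.

\begin{theorem}\label{thm:decay}
Let $H$ be a Hamiltonian on any graph of degree at most $b$, with gap $\gamma$
and ground state $u$. For $k\ge1$ put $r_0:=r_0(q,b,k,\gamma/16)$ and
$s:=40q\sqrt{k/\gamma}$. Then every set $\alpha$ with $|\partial\alpha|\le k$
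satisfies
\begin{equation}\label{eq:decay}
  e_\alpha(u,r)\le4\,(r_0/r)^{1/s}\quad(r>0),\qquad
  \Ent(\alpha)\le2\ln r_0+16s+1 .
\end{equation}
\end{theorem}
\begin{proof}
The split operator on $V_\alpha\otimes V_{\bar\alpha}$ has gap
$g=\gamma/(kq^2)$. The vector $v$ of Theorem~\ref{thm:start} satisfies
\eqref{eq:seed} with rank $r_0$ and $G_0=\pi(v)$, which has trace $1$. Apply
Proposition~\ref{prop:mark} with $\delta=2(r_0/r)^{1/s}$. It gives a tensor of
rank at most $r$ within $2\delta$ of $u$. If $\delta>\frac12$, the first bound is
trivial.

Let $\iota$ be a random index that equals $i$ with probability $\sigma_i^2$. The
first bound gives $\Pr(\ln\iota>\ln r_0+t)\le16e^{-2t/s}$, and so
$\mathbb E\ln\iota\le\ln r_0+8s$. Gibbs' inequality, with comparison weights
proportional to $i^{-2}$, gives $\Ent(\alpha)\le2\,\mathbb E\ln\iota+1$.
\end{proof}

For bounded width, the dependence on the size of the cut becomes linear.

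\begin{corollary}\label{cor:area}
Let $H$ have gap $\gamma$ and a dimension tree of width at most $w$. There is a
constant $C$, depending only on $q,w,\gamma$, such that
\[
  \Ent(\alpha)\le C\,|\partial\alpha|\qquad
  \text{for every }\alpha\subset\{1,\dots,d\}.
\]
\end{corollary}
\begin{proof}
If $\partial\alpha$ is empty, the unique ground state is a product across the cut
and $\Ent(\alpha)=0$. Otherwise, let $\Lambda$ be the set of endpoints of the
edges in $\partial\alpha$. Call a node of the dimension tree \emph{special} if it
is the root, if it is a leaf in $\Lambda$, or if both of its children meet
$\Lambda$. There are at most $2|\Lambda|\le4|\partial\alpha|$ special nodes.

Assign each site to the smallest special node containing it. This partitions the
sites into sets $\omega_\beta$, indexed by the special nodes $\beta$. Below
$\beta$ there are at most two maximal special nodes, one for each child that
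meets $\Lambda$. The set $\omega_\beta$ is $\beta$ with these nodes removed.
Hence $|\partial\omega_\beta|\le3w$.

Each $\omega_\beta$ is a singleton or is disjoint from $\Lambda$. In either case
it contains no edge of $\partial\alpha$, so
$\partial(\alpha\cap\omega_\beta)\subset\partial\omega_\beta$. Subadditivity
gives $\Ent(\alpha)\le\sum_\beta\Ent(\alpha\cap\omega_\beta)$. Each term is
bounded by Theorem~\ref{thm:decay} with $b=w$ and $k=3w$.
\end{proof}

\section{Hierarchical Tucker--Galerkin Sweep (HT-GS)}\label{sec:gs}

From now on, $H$ has gap $\gamma$ and ground state $u$, and a dimension tree of
width at most $w$ is given. The method visits each node $\alpha$ once, from the
leaves to the root. It selects $U_\alpha$ inside
$W:=U_{\alpha_1}\otimes U_{\alpha_2}$ by the cycle
\[
  \textbf{SOLVE}\rightarrow\textbf{ESTIMATE}
  \rightarrow\textbf{MARK and COARSEN}.
\]
The routines use only the matrices $A$ and $X_i$ on $W$ from
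Section~\ref{sec:prec}. We fix
\begin{equation}\label{eq:par}
  p:=wq^2,\qquad g:=\frac{\gamma}{2p},\qquad \kappa:=\frac g{200},\qquad
  r\in\N,\quad r\ge r_*:=\big\lceil r_0\,(4/\kappa)^s\big\rceil,
\end{equation}
where $r_0$ and $s$ are those of Theorem~\ref{thm:decay} for $b=k=w$. The integer
$r_*$ depends only on $q,w,\gamma$. By \eqref{eq:decay},
\begin{equation}\label{eq:tail}
  e_\alpha(u,r)\le\kappa\qquad\text{for every node }\alpha .
\end{equation}

\subsection{SOLVE}
We need a matrix $G_0$ as in \eqref{eq:seed}, but we have no access to the ground
state of the sites outside $\alpha$. We therefore try all small models of these
sites. Finite nets of boundary data are used for chains in \cite{AAI,LVV,Hua},
and the attachment of a model environment goes back to \cite{Whi}.

Let $\mc E$ be the set of all tuples $E=(\hat B,\hat Y_1,\dots,\hat Y_p)$ of
Hermitian matrices of a common size $r'\le r$ whose entries have real and
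imaginary parts in $\frac\kappa r\mathbb Z\cap[-2\kappa^{-2},2\kappa^{-2}]$. Then
\[
  |\mc E|\le r\,(5r\kappa^{-3})^{(p+1)r^2},
\]
which does not depend on $d$ or on the tolerance. For each $E\in\mc E$, the
routine computes a ground state $v_E$ of
\[
  L_E:=A\otimes I+I\otimes\hat B+\frac1p\sum_{i=1}^pX_i\otimes\hat Y_i
  \quad\text{on }W\otimes\C^{r'} .
\]
It returns $G_0:=\sum_{E\in\mc E}\pi(v_E)$, which has trace $|\mc E|$.

\begin{lemma}\label{lem:solve}
Let $L$ be any split operator on a space $W\otimes W'$ with the given matrices
$A$ and $X_i$. Suppose that it has a ground state $\tilde u$ with
$e(\tilde u,r)\le2\kappa$. Then some unit vector $v\in W\otimes W'$ satisfies
\eqref{eq:seed} with the output $G_0$ of \textbf{SOLVE}.
\end{lemma}
\begin{proof}
Let $Q$ be the spectral projection of $B$ for $[0,\kappa^{-2}]$, and put
$z:=(I\otimes Q)\tilde u$. Since
$\ip{\tilde u}{(I\otimes B)\tilde u}\le\mu\le1$, we have
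$\|\tilde u-z\|\le\kappa$. The map $I\otimes Q$ increases neither norms nor
ranks, so $e(z,r)\le2\kappa$. Let $z'$ be the SVD truncation of $z$ to rank $r$.
Two applications of Lemma~\ref{lem:trunc} give $J(z')\le6\kappa$. As
$\|z'\|\ge1-3\kappa$, we obtain $J(z')\le7\kappa\|z'\|^2$.

The right factors of $z'$ span a subspace $W''\subset\ran Q$ of some dimension
$r'\le r$. We identify it isometrically with $\C^{r'}$. The compression $L'$ of
$L$ to $W\otimes W''$ has an eigenvalue at most $\mu+7\kappa$. The compressions
of $B$ and $Y_i$ to $W''$ have norms at most $\kappa^{-2}$ and $1$, respectively.
Rounding their entries changes each of them by at most $\kappa$ in norm. This
yields an $E\in\mc E$ with $\|L'-L_E\|\le2\kappa$.

Let $v$ be $v_E$, regarded as an element of $W\otimes W''$. Then $\rank v\le r$
and $\pi(v)=\pi(v_E)\le G_0$. Moreover,
$J(v)\le7\kappa+2\|L'-L_E\|\le11\kappa\le g/16$.
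\end{proof}

\subsection{ESTIMATE}
This routine returns the matrix $G=\sum_{j=0}^N\Phi^j(G_0)$ of
\eqref{eq:Ntheta}. No quadrature is needed. If $F$ denotes the bracket in
\eqref{eq:Phi}, the integral is the solution $Z$ of the Lyapunov equation
$Z+AZ+ZA=F$. In an eigenbasis of $A$, this equation is solved entry by entry.

\subsection{MARK and COARSEN}
We mark the eigenvectors of $G$ with eigenvalue above $\theta$ and let $U_\alpha$
be their span. Their coordinates in $U_{\alpha_1}\otimes U_{\alpha_2}$ form the
transfer tensor at $\alpha$.

We also store the compressions to $U_\alpha$ of $H_\alpha$ and of the matrices
\eqref{eq:basis} at the sites of $\alpha$ that meet $\partial\alpha$. There are
at most $w$ such sites. Every edge between two siblings has one endpoint in each
of them. Its term is thus a linear combination of tensor products of stored
matrices. Hence the data stored at the two children determine $A$ and the $X_i$
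at the parent.

\subsection{HT-GS Algorithm}
Algorithm~\ref{alg} combines the three routines.

\begin{algorithm}[ht]
\caption{\textbf{HT-GS}}\label{alg}
\begin{algorithmic}[1]
\REQUIRE The terms $h_e$, a dimension tree, the parameters \eqref{eq:par}, a
tolerance $0<\varepsilon\le\gamma\kappa^2$.
\STATE $\delta\leftarrow\sqrt{\varepsilon/w}\,/(2d)$, and $N,\theta$ as in
\eqref{eq:Ntheta}
\STATE $U_{\{j\}}\leftarrow V_j$ for $j=1,\dots,d$
\FOR{each interior node $\alpha$ other than the root, children before parents}
\STATE assemble $A,X_1,\dots,X_p$ on $W=U_{\alpha_1}\otimes U_{\alpha_2}$
\STATE $G_0\leftarrow\textbf{SOLVE}(A,X_1,\dots,X_p)$
\STATE $G\leftarrow\textbf{ESTIMATE}(G_0,N)$
\STATE $U_\alpha\leftarrow\textbf{MARK and COARSEN}(G,\theta)$
\ENDFOR
\RETURN a ground state $u_\varepsilon$ of the compression of $H$ to the product
of the two spaces below the root
\end{algorithmic}
\end{algorithm}

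The roles of the parameters are as follows.
\begin{itemize}
\item $r$ and $\kappa$ are the size and the resolution of the model
environments. They do not depend on $d$ or $\varepsilon$.
\item $\delta$ controls the error committed at one node.
\item $N$ is the degree of the iteration that is majorized by $G$.
\item $\theta$ is the marking threshold.
\end{itemize}

\subsection{Convergence of HT-GS}
At each node we approximate the ground state of the current Galerkin problem
rather than $u$ itself. As a result, the energy errors add up and are not
amplified.

\begin{proposition}\label{prop:conv}
The output of Algorithm~\ref{alg} is a unit vector with
\[
  \ip{u_\varepsilon}{Hu_\varepsilon}\le\lambda_1+\varepsilon,\qquad
  |\ip{u}{u_\varepsilon}|^2\ge1-\varepsilon/\gamma .
\]
\end{proposition}
\begin{proof}
At any stage, the maximal nodes $\beta$ for which $U_\beta$ has been defined form
a partition of $\{1,\dots,d\}$. The current \emph{trial space} is the tensor
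product of these $U_\beta$. Let $\tilde H$ be the compression of $H$ to it, with
lowest eigenvalue $\tilde\lambda$ and ground state $\tilde u$. Initially
$\tilde\lambda=\lambda_1$, and the loop has fewer than $d$ passes. It suffices to
show that, as long as $\tilde\lambda\le\lambda_1+\varepsilon$, one pass increases
$\tilde\lambda$ by at most $\varepsilon/d$.

1. When $\alpha$ is visited, the trial space has the form $W\otimes W'$ with
$W'\subset V_{\bar\alpha}$. By Section~\ref{sec:prec}, $\tilde H/p$ is a split
operator $L$ plus a constant. By the min-max principle, every eigenvalue of
$\tilde H$ after the first is at least $\lambda_1+\gamma$. Since
$\varepsilon\le\gamma/2$, the operator $L$ has gap $g$.

2. The gap of $H$ gives
\begin{equation}\label{eq:overlap}
  \|\tilde u-\ip{u}{\tilde u}u\|^2=1-|\ip{u}{\tilde u}|^2
  \le\varepsilon/\gamma\le\kappa^2 .
\end{equation}
With \eqref{eq:tail}, this yields $e_\alpha(\tilde u,r)\le2\kappa$. The nonzero
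singular values of $\tilde u$ are the same in $W\otimes W'$ and in
$V_\alpha\otimes V_{\bar\alpha}$, so Lemma~\ref{lem:solve} applies. By
Proposition~\ref{prop:mark}, the orthogonal projection $P$ onto $U_\alpha$
satisfies $\|z\|\le2\delta$, where $z:=\tilde u-(P\otimes I)\tilde u$.

3. The vector $\tilde u-z$ lies in the next trial space $U_\alpha\otimes W'$. Its
squared norm is at least $1-4\delta^2\ge\frac12$. Since
$(\tilde H-\tilde\lambda)\tilde u=0$ and $0\le H\le wd/2$,
\[
  \ip{\tilde u-z}{(\tilde H-\tilde\lambda)(\tilde u-z)}
  =\ip{z}{(\tilde H-\tilde\lambda)z}\le2wd\,\delta^2 .
\]
So $\tilde\lambda$ increases by at most $4wd\,\delta^2=\varepsilon/d$.

The output is the ground state on the last trial space, which proves the energy
bound. The overlap bound follows as in \eqref{eq:overlap}.
\end{proof}

\subsection{Complexity}
We count operations in exact arithmetic and charge $O(n^3)$ for a Hermitian
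eigendecomposition of size $n$, as is customary for SVD-based tensor methods.

\begin{theorem}\label{thm:main}
For all $q,w$ and $\gamma\in(0,1]$ there are a constant $C$ and a deterministic
algorithm with the following property. The input is a Hamiltonian on $d$ sites of
dimension $q$ with gap $\gamma$, a dimension tree of width at most $w$, and
$\varepsilon\in(0,1]$. The output is a unit vector $u_\varepsilon$ in HT format
with
\[
  \ip{u_\varepsilon}{Hu_\varepsilon}\le\lambda_1+\varepsilon,\qquad
  |\ip{u}{u_\varepsilon}|^2\ge1-\varepsilon/\gamma .
\]
Its ranks and the number of operations are at most
\[
  C\big(d/\sqrt\varepsilon\big)^{57q\sqrt{w/\gamma}}
  \qquad\text{and}\qquad
  C\big(d/\sqrt\varepsilon\big)^{350q\sqrt{w/\gamma}},
\]
respectively. This covers all trees of degree $b$, with $w=b$, and all graphs of
degree $b$ and treewidth $t$, with $w=b(t+1)$.
\end{theorem}
\begin{proof}
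Replacing $\varepsilon$ by $\min\{\varepsilon,\gamma\kappa^2\}$ affects only $C$.
We run Algorithm~\ref{alg} with $r=r_*$. The error bounds are those of
Proposition~\ref{prop:conv}. By Proposition~\ref{prop:mark}, every $U_\alpha$ has
dimension at most
\[
  \hat r:=\max\Big\{q,\ r\,|\mc E|\,
  \big(4d\sqrt{w/\varepsilon}\big)^{40/\sqrt g}\Big\},
  \qquad\text{where }\frac{40}{\sqrt g}\le57q\sqrt{w/\gamma}.
\]
This bound does not involve $\dim W$, so it does not deteriorate from one level
of the tree to the next.

At each node we have $\dim W\le\hat r^2$. \textbf{SOLVE} treats $|\mc E|$
eigenvalue problems of size at most $r\hat r^2$. Assembly, \textbf{ESTIMATE} and
\textbf{MARK and COARSEN} need $O(N)$ sums, products and eigendecompositions of
matrices of size at most $\hat r^2$. The work at the root is smaller. The total
is $O(dN\hat r^6)$ with $N=O(\ln(d/\varepsilon))$, where the constants depend
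only on $q,w,\gamma$. This is within the stated bound.
\end{proof}

\subsection{Discussion}
We comment on the hypotheses and on what the results leave open.

\subsubsection*{I}
A bound on the local interaction strength is needed in Theorem~\ref{thm:decay},
by the examples of \cite{AHL}. The gap is needed in Theorem~\ref{thm:main} under
standard complexity assumptions, since without it the ground energy problem is
QMA-hard already on chains \cite{AGIK}. Some restriction on the graph is needed
too. On general graphs of bounded degree, the gapped problem contains classical
constraint satisfaction with a unique solution.

\subsubsection*{II}
The proof of Theorem~\ref{thm:start} uses an ultrafilter and (N3), and it gives
no value for $r_0$. The constants $C$ above are therefore not explicit, and the
algorithm of Theorem~\ref{thm:main} contains the fixed integer $r_*$, which we do
not compute. One may instead take the largest $r$ with $|\mc E|\le d$, or $r=1$
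if there is none. For given $q,w,\gamma$, this is a fully specified algorithm. It
always has polynomial cost, because step 4 of Proposition~\ref{prop:mark} does
not use \eqref{eq:seed}. It meets the error bounds for all sufficiently large
$d$, because then $r\ge r_*$. Neither version is meant for practical use, and we
report no numerical experiments.

\subsubsection*{III}
For graphs of large width, Theorem~\ref{thm:decay} gives no usable dependence on
$|\partial\alpha|$, so it does not imply the two-dimensional area law of
\cite{OA1}. We also assume that $\lambda_1$ is simple. The algorithms of
\cite{ALVV,Abr} allow polynomial degeneracy on their smaller classes of graphs.

\section{Conclusion}

Unique gapped ground states on graphs of bounded degree and bounded treewidth
obey an area law and can be computed in polynomial time. In particular, this
holds on all trees of bounded degree, with no condition on their growth. On
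arbitrary graphs of bounded degree, the entropy across a cut is bounded in terms
of the number of cut edges.

The separable preconditioner serves two purposes. It expresses the ground energy
through the norm of a finite sum of tensor products, to which nuclearity applies.
It also yields an iteration whose contractions can be majorized from one side of
the cut, which makes the Galerkin sweep possible. Two natural problems remain: an
explicit bound for $r_0$, and an extension to degenerate ground states.

\end{document}
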